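\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\Aa}{\mathcal A}\newcommand{\p}{\partial}
\newcommand{\om}{\omega}\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}[corollary]{Lemma}
\newtheorem{proposition}[corollary]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[corollary]{Example}
\newtheorem{remark}[corollary]{Remark}

\begin{document}
\title{Sharp uniruling for non-monotone Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction.}

We show that a large class of Lagrangian submanifolds, not assumed to be monotone, is uniruled by holomorphic curves with the best possible bound on the area. The class is defined by a condition on the based loop space, and contains all orientable aspherical manifolds.

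Our starting point is the main geometric application of cluster homology. Cornea and Lalonde \cite{CL} state a dichotomy for a displaceable, orientable, relatively spin Lagrangian $L^n$. Either every point of $L$ lies on a holomorphic disk of area at most the displacement energy $E(L)$, or $L$ bounds a disk of non-positive Maslov index. If $H_{2i}(L;\Q)=0$ for $0<2i<n$ they obtain the first alternative, and with it the bound $w(L)\le 2E(L)$ on the relative Gromov width. The transversality theory behind this is deferred in \cite{CL} to another paper.

Barraud and Cornea \cite[Conjecture 3.15]{BC1} conjectured a stronger statement, for any two Hamiltonian isotopic Lagrangians, in which strips are allowed and the Hofer distance replaces $E(L)$. It holds for monotone Lagrangians and for orientable surfaces \cite{Ch1,Ch2}, and it is false in general \cite{DR}. For non-monotone aspherical Lagrangians of higher dimension, even for tori in $\C^3$, the best bound known to us in terms of $E(L)$ is $w(L)\le4E(L)$ \cite{BM,FL}. We prove the conjecture, with the sharp constant $2$, for every orientable $L$ whose based loop space has no odd homology. The ambient manifold may be any one that contains no symplectically positive sphere class of area at most the Hofer distance.

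The idea is to do Floer theory with a very small piece of a cotangent fibre at a point $p\in L$. Normally this is impossible, because curves escape through the edge of the fibre. We show that they can escape only if there is a holomorphic curve through $p$. If there is none, we obtain a filtered complex whose graded pieces are copies of the homology of the loop space. The Hamiltonian isotopy makes the unit of this complex a boundary, and this requires a class of degree one. We never count a disk with boundary on $L$, so no virtual technique is needed.

Here are our standing assumptions. The symplectic manifold $(M^{2n},\om)$ is closed or geometrically bounded. Almost complex structures are $\om$-compatible and agree outside a compact set with a fixed geometrically bounded one. The Lagrangian $L$ is closed and connected. The field $\Bbbk$ is $\Z/2$, or is arbitrary if $L$ is orientable and relatively spin. We write $A_M$ for the infimum of the positive values of $\om$ on $\pi_2(M)$. Thus $A_M=\infty$ for $\C^n$, for Liouville manifolds, and whenever $\om|_{\pi_2(M)}=0$.

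\section{Overview of the main constructions and results.}

\subsection{The main theorem}
A \emph{$J$-disk} is a non-constant $J$-holomorphic map $(D,\p D)\to(M,L)$. Given a second Lagrangian $L'$, a \emph{$J$-strip} is a $J$-holomorphic map $u:\R\times[0,1]\to M$, of finite area and with relatively compact image, such that $u(s,0)\in L$ and $u(s,1)\in L'$. For a compactly supported Hamiltonian $K$ put $\|K\|=\int_0^1(\max K_t-\min K_t)\,dt$. The Hofer distance $\nabla(L,L')$ is the infimum of $\|K\|$ over all $K$ with $\phi^1_K(L')=L$, and $E(L)$ is the infimum of $\nabla(L,L')$ over all $L'$ disjoint from $L$. We denote the Maslov index by $\mu$ and the based loop space by $\Omega L$.

\begin{theorem}\label{main}
Let $L'$ be Hamiltonian isotopic to $L$, with $\nabla(L,L')<A_M$. For every $J$, at least one of the following holds.
\begin{itemize}
\item[i.] Every point of $L\setminus L'$ lies on the boundary of a $J$-disk or of a $J$-strip of area at most $\nabla(L,L')$.
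\item[ii.] There are $J$-disks $u_1,\dots,u_q$, $q\ge1$, of total area at most $\nabla(L,L')$, such that
$$H_{1-\mu(u_1)-\dots-\mu(u_q)}(\Omega L;\Bbbk)\neq0 .$$
\end{itemize}
\end{theorem}

Call $L$ \emph{even} if it is orientable and $H_i(\Omega L;\Bbbk)=0$ for all odd $i$, for one of the allowed fields. Maslov indices on an orientable Lagrangian are even, so ii.\ is impossible for such an $L$.

\begin{corollary}\label{bc}
If $L$ is even and $\nabla(L,L')<A_M$, then i.\ holds for every $J$.
\end{corollary}

\subsubsection{First remarks and examples}

\begin{example}
An orientable $L$ is even in each of the following cases.
\begin{itemize}
\item[a.] $L$ is aspherical. No spin condition is needed.
\item[b.] The universal cover of $L$ is homotopy equivalent to a product of odd-dimensional spheres and compact Lie groups (by Bott's theorem for the latter).
\item[c.] $L$ is relatively spin and $\pi_{2i}(L)\otimes\Q=0$ for all $i\ge1$ (by the Milnor--Moore theorem).
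\end{itemize}
Alternative ii.\ is also impossible, with no assumption on the topology of $L$, if all $J$-disks have Maslov index at least $2$.
\end{example}

\begin{remark}
Alternative ii.\ cannot be dropped. The embeddings $S^1\times S^{2m}\subset\C^{2m+1}$ of \cite{EEMS} are not uniruled \cite{DR}. Their generator of positive area has Maslov index $2-2m$, and $H_{2m-1}(\Omega S^{2m})\ne0$. Orientability cannot be dropped from Corollary \ref{bc} either, since there are non-uniruled non-orientable surfaces in $\C^2$ \cite{DR}.
\end{remark}

\begin{remark}\label{compare}
A displaceable orientable $L$ has zero Euler characteristic. By Poincar\'e duality, the homological hypothesis of \cite{CL} then leaves only the rational cohomology of an odd sphere or of a product of two odd spheres. In particular it excludes $T^n$ for $n\ge3$. Those manifolds satisfying it that are nilpotent spaces fall under c.\ above.
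\end{remark}

\subsubsection{Relations to other constructions}\

A. The closest earlier work is that of Borman and McLean \cite{BM}. They prove $w(L)\le4E(L)$ for orientable, non-positively curved $L$ in a Liouville manifold. We take from them the idea of replacing $L$ by a Hamiltonian that generates its geodesic flow, and of testing this Hamiltonian against a cotangent fibre. They also suggest that the curvature assumption could be replaced by the absence of geodesic loops of index $1-\mu(v)$, perhaps only for holomorphic $v$. Alternative ii.\ is a homological form of their suggestion. Their auxiliary Lagrangian is global and crosses the whole ball, which costs a second reflection and gives the factor $4$. Ours is local, and the new point is that it can be used at all.

B. The use of loop spaces to organize holomorphic disks is due to Fukaya \cite{Fu}. With chain level string topology, Faisal and Y.~Li \cite{FL} obtain $w(L)\le 4E(L)$ for aspherical spin Lagrangians in Liouville domains with $c_1=0$, along with bounds by Gutt--Hutchings capacities. S.~Li \cite{Li1,Li2} uses disks in $\C^n$ to deform the chains on $\Omega L$, and obtains uniruling families from a topological assumption on $\Omega L$. We therefore do not claim as new the bare existence of disks in $\C^n$ under an assumption of this kind. Our contribution is the sharp area bound, the statement for pairs $L,L'$, and the generality in $M$ and $L$.

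C. The direct limit in \S\ref{floer} is of the type introduced in \cite{FHW}. The equation in \S\ref{kill} is adapted from the arguments of Gromov, Chekanov and Oh \cite{Gr,Che,Oh}. The killing of the unit plays the part of the free terms in \cite{CL}.

\subsection{Applications}

\subsubsection{The Gromov--Sikorav problem}
\begin{corollary}\label{gs}
Let $L$ be even, with $E(L)<A_M$. For every $J$, each point of $L$ lies on the boundary of a $J$-disk of area at most $E(L)$.
\end{corollary}
\begin{proof}
The segments $u(\{s\}\times[0,1])$ of a $J$-strip become short as $|s|\to\infty$, so its ends approach $L\cap L'$. There are thus no strips when $L\cap L'=\emptyset$. Apply Corollary \ref{bc} to disjoint $L'$ with $\nabla(L,L')\to E(L)$, and use Gromov compactness. No sphere can bubble off.
\end{proof}

\subsubsection{The relative Gromov width}
Let $w(L;L')$ be the supremum of $\pi R^2$ over the symplectic embeddings $B^{2n}(R)\to M\setminus L'$ under which the preimage of $L$ is $B^{2n}(R)\cap\R^n$. Put $w(L)=w(L;\emptyset)$.

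\begin{corollary}\label{width}
If $L$ is even, then
$$w(L;L')\le2\nabla(L,L')\qquad\text{and}\qquad w(L)\le 2E(L),$$
provided $\nabla(L,L')<A_M$, respectively $E(L)<A_M$. For $M=\C P^n$ no proviso is needed.
\end{corollary}
\begin{proof}
We use the argument of \cite{BC2}. Choose $J$ standard on the ball, and take the curve through its center given by Corollary \ref{bc} or \ref{gs}. Reflecting in $\R^n$ the part of the curve that lies in the ball gives a proper holomorphic curve through $0$, of area at least $\pi R^2$. So the original curve has area at least $\pi R^2/2$. In $\C P^n$ every ball has $\pi R^2\le A_M$ \cite{Gr}, so the inequalities are trivial when the proviso fails.
\end{proof}

The constant $2$ is optimal in every dimension. A product in $\C^n$ of circles of areas $a_1\le\dots\le a_n$ has $E\le a_1$. It has $w\ge2a_1$, since a disk of any area less than $2a_1$ embeds relative to each circle. For products of spheres the topological hypothesis is optimal too.

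\begin{corollary}
Let $L$ be a product of spheres that admits a Lagrangian embedding in $\C^n$. Then all such embeddings satisfy $w(L)\le2E(L)$ if and only if every factor has odd dimension.
\end{corollary}
\begin{proof}
If all factors are odd, apply Corollary \ref{width}. In any case one factor is a circle, since $H^1(L;\R)\neq0$ \cite{Gr}. By \cite{DR}, a product of $S^1\times S^{2m}$ with further spheres has an embedding of infinite width.
\end{proof}

\section{Curves with boundary near $L$.}\label{curves}

From now on we fix $L'$ and $J$, put $e=\nabla(L,L')$, and assume that i.\ fails at a point $p\in L\setminus L'$. We must prove ii.

\subsection{Choices}
Let $\Gamma\subset H_2(M,L;\Z)$ consist of $0$ and of all sums of classes of $J$-disks. By Gromov compactness, only finitely many elements of $\Gamma$ have area below a given bound. We can choose $e'$ with $e<e'<A_M$, and a closed neighborhood $B$ of $p$ disjoint from $L'$, such that:
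\begin{itemize}
\item[(a)] no element of $\Gamma$ has area in $(e,e']$;
\item[(b)] no $J$-disk of area at most $e'$ has a boundary point in $B$, and no $J$-strip $u$ of area at most $e'$ has a point $u(s,0)$ in $B$.
\end{itemize}
Indeed, if (b) always failed, there would be disks or strips of area at most $e+o(1)$ with a marked boundary point whose image tends to $p$. For strips, translate this point to $(0,0)$. No sphere can bubble off, so the limit or one of its disk bubbles would be a curve as in i.\ with $p$ on its boundary.

Fix $K$ with $\phi^1_K(L')=L$ and $\|K\|<e'$. Choose a metric on $L$ for which all geodesic loops at $p$ are non-degenerate; a generic metric will do \cite{BG}. Let $r$ be the norm on $T^*L$, let $\lambda$ be the canonical $1$-form, and put $N_t=\{r\le t\}$. After rescaling the metric, identify a neighborhood $U$ of $L$ symplectically with $N_1$. We do this so that the fibre $F=T_p^*L$ satisfies $T_pF=JT_pL$.

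The normal bundle of $F$ for the metric $\om(\cdot,J\cdot)$ is $J(TF)$. Its exponential map gives coordinates $(x,y)\in\R^n\times\R^n$ centered at $p$ in which $F=\{x=0\}$ and $J(TF)=\ker dy$ along $F$. We may assume that $J$ and the metric are standard at $p$. Set
$$f=2|y|^2-|x|^2 .$$
The point $p$ is critical for $f$, the Levi form of $f$ there is $2|\cdot|^2$, and $y=O(|x|^2)$ on $L$. Shrinking $B$ to a small coordinate ball in $U$, we obtain:
\begin{itemize}
\item[(f1)] $f\circ u$ is subharmonic for every $J$-holomorphic $u$ with values in $B$;
\item[(f2)] its normal derivative vanishes along boundary arcs mapped to $F$, because $df=0$ on $J(TF)$;
\item[(f3)] in $B\setminus\{p\}$ we have $f>0$ on $F$ and $f<0$ on $L$.
\end{itemize}
In particular the compact set $Z=\p B\cap\{f\ge0\}$ is disjoint from $L$.

The curves that we will count have boundary in $U$ and energy at most $e'$, and are $J$-holomorphic outside $U\cup\operatorname{supp}K$. By the monotonicity lemma \cite{Si} they lie in a fixed compact set. All maps in this section take values in that set and are continuous up to the boundary, unless they arise as limits.

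A map $u$ on a hyperbolic Riemann surface is \emph{$\rho$-holomorphic} if it is holomorphic for a domain-dependent family $J_z$ that equals $J$ outside $U$ and is $\rho$-close to $J$ in the $C^1$-norm. Derivatives in $z$ are measured with the hyperbolic metric of the interior. By the Schwarz--Pick lemma, this property survives restriction and conformal reparametrization.

\subsection{Limits}
The boundaries of our curves will lie near $L$, but may oscillate wildly. The next lemma shows that the limits nevertheless have smooth boundary on $L$.

\begin{lemma}\label{limit}
Let $u_k:(-1,1)\times[0,1)\to M$ be $\rho_k$-holomorphic, of area at most $e'$, with $u_k(s,0)\in N_{\rho_k}$ and $\rho_k\to0$.
\begin{itemize}
\item[1.] A subsequence converges in $C^1_{loc}$, on $\{t>0\}$, to a $J$-holomorphic map $v$ of area at most $e'$, and $\int\dist(v(s,t),L)^2ds\to0$ as $t\to0$.
\item[2.] Every $J$-holomorphic $v$ with these two properties extends smoothly to $t=0$, with boundary on $L$.
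\item[3.] For almost every $s$, a further subsequence converges to $v$ uniformly on $\{s\}\times[0,\frac12]$.
\end{itemize}
\end{lemma}

\begin{proof}
1. A blow-up of the gradient in the interior would produce a sphere of area in $(0,e']$, which is impossible as $e'<A_M$. Elliptic estimates give the convergence. Integrating $\p_tu_k$ vertically gives $\int\dist(u_k(s,t),L)^2ds\le C(\rho_k^2+te')$.

2. The function $d=\dist(v,L)$ is in $W^{1,2}$ and has zero trace. Let $z$ be a point at height $t$, and let $\epsilon$ be the energy of $v$ on the square of side $2t$ centered at $z$. Then $\epsilon\to0$ as $t\to0$. The Poincar\'e inequality bounds the mean of $d^2$ on this square by $C\epsilon$. The mean value inequality \cite[\S4.3]{MS} bounds the oscillation of $v$ within distance $t/2$ of $z$ by $C\sqrt\epsilon$. Hence $d(z)\to0$. So near the boundary $v$ takes values in $U$, where $\om=d\lambda$ and $|\lambda|\le Cd$.

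Let $\Phi(t)$ be the area of $v$ on the half-disk of radius $t$ about a boundary point. Let $\ell(t)$ be the length of the image of its semicircle, so that $\ell(t)^2\le\pi t\,\Phi'(t)$. Apply Stokes' theorem to the part of the half-disk above height $\sigma$. The horizontal side contributes at most
$$C\Big(\int d^2\,ds\Big)^{1/2}\Big(\int|\p_sv|^2ds\Big)^{1/2}\le C\Big(\sigma\int|\p_sv(s,\sigma)|^2ds\Big)^{1/2}.$$
As the energy is finite, this tends to $0$ along a sequence $\sigma\to0$. So for almost every $t$, $\Phi(t)$ is the integral of $\lambda$ along a path of length $\ell(t)$ with ends on $L$.

For short paths this integral is at most $c\,\ell(t)^2$, for any $c>1/2\pi$; this is the isoperimetric inequality of \cite[\S4.4]{MS}. Thus $\Phi\le\frac23t\Phi'$ when $\ell(t)$ is small. When $\ell(t)$ is not small, the same inequality holds for small $t$ because $\Phi(t)$ is small. Therefore $\Phi(t)\le Ct^{3/2}$, locally uniformly in the center. The mean value inequality now gives $|dv|\le Ct^{-1/4}$ at height $t$. So $v$ is in $W^{1,3}$ up to the boundary, and is smooth by \cite[Theorem B.4.1]{MS}.

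3. By Fatou's lemma, for almost every $s$ a subsequence of $\int|\p_tu_k(s,t)|^2dt$ is bounded. This subsequence is equicontinuous on the segment.
\end{proof}

Call a point $z$ \emph{shielded} for $u$ if it is surrounded by a simple closed curve, in the interior of the domain, on which $u$ avoids $B$. Let $D^+$ be the closed upper half of the unit disk.

\begin{lemma}\label{shield}
There are $\rho,\kappa>0$ with the following property. If $u:D^+\to M$ is $\rho$-holomorphic, of area at most $e'$, and $u([-1,1])\subset N_\rho$, then every $z\in u^{-1}(Z)$ with $|z|\le\kappa$ is shielded.
\end{lemma}
\begin{proof}
Otherwise there are $u_k$, $\rho_k\to0$ and unshielded points $z_k\to0$ with $u_k(z_k)\in Z$. Since $Z\cap L=\emptyset$, we have $\operatorname{Im}z_k>0$ for large $k$. Put $v_k(z)=u_k(\operatorname{Re}z_k+z\operatorname{Im}z_k)$. By Lemma \ref{limit}, a subsequence converges to a map $v$ on the upper half-plane with boundary on $L$ and $v(i)\in Z$. Removing the singularity at infinity, $v$ is a $J$-disk of area at most $e'$. By (b) its boundary avoids $B$. So $v$ avoids $B$ on a large hyperbolic circle about $i$. The same is then true of $v_k$, a contradiction.
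\end{proof}

If the domain is a disk whose whole boundary is mapped to $N_\rho$, then all points of $u^{-1}(Z)$ are shielded. Indeed, we can identify the domain with the half-plane so that a given point becomes $i\kappa$.

\begin{lemma}\label{class}
For $\rho$ small, every $\rho$-holomorphic map $(D,\p D)\to(M,N_\rho)$ of area at most $e'$ has its class in $\Gamma\subset H_2(M,L)=H_2(M,U)$.
\end{lemma}
\begin{proof}
Let $\alpha>0$ be a lower bound for the areas of $J$-disks. Consider a sequence $u_k$ of such maps, with $\rho_k\to0$ and upper limit of the areas less than $q\alpha$. We show, by induction on the integer $q$, that a subsequence has its classes in $\Gamma$. The case $q=0$ is vacuous.

If infinitely many $u_k$ lie in $U$, their class is $0$. Otherwise reparametrize so that $u_k(0)\notin U$. By Lemma \ref{limit}, a subsequence converges to a $J$-disk $v$, uniformly along two radii. Let $t_k\to1$ so slowly that the $C^1$-distance from $u_k$ to $v$ on $\{|z|\le t_k\}$ tends to $0$. The two radii cut $\{t_k\le|z|\le1\}$ into two disks. Their boundaries are mapped to $N_{\rho_k'}$ with $\rho_k'\to0$, and the upper limit of their areas is less than $(q-1)\alpha$. For large $k$, $[u_k]$ is the sum of $[v]$ and of their two classes. The induction hypothesis applies to both.
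\end{proof}

\subsection{Long strips}
Our conventions are $\om(\cdot,X_H)=dH$ and $E(u)=\int|\p_su|^2$. For $\eps>0$, let $\chi:[0,1]\to[0,1]$ be non-decreasing, equal to $0$ for $t\le1-\eps$ and to $1$ for $t\ge1-\eps/2$. The Hamiltonian $K^\eps_t=\chi'(t)K_{\chi(t)}$ has the same norm and time-one map as $K$. For a function $\zeta(s)$, consider the equation
\begin{equation}\label{eq}
\p_su+J_z(u)\big(\p_tu-\zeta(s)X_{K^\eps_t}(u)\big)=0 .
\end{equation}

\begin{lemma}\label{long}
There are $\eps,\rho>0$ and $R_0\ge5$ with the following property. Let $u$ solve \eqref{eq} on $[-R_0,R_0]\times[0,1]$ with $\zeta=1$ and with $J_z$ as in the definition of $\rho$-holomorphic maps. Assume $E(u)\le e'$ and $u(s,0),u(s,1)\in N_\rho$. Then:
\begin{itemize}
\item[1.] $u([-1,0]\times\{0\})$ is not contained in $B$;
\item[2.] there is a rectangle $Q=[s_-,s_+]\times[0,\sigma]$, with $s_-<-3$, $s_+>3$ and $\sigma<1-\eps$, such that $u$ avoids $B$ on its top and vertical sides, and all points of $Q\cap u^{-1}(Z)$ are shielded.
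\end{itemize}
\end{lemma}
\begin{proof}
Take counterexamples $u_k$ with $\eps=\rho=1/k$ and $R_0=k$. They are $\frac1k$-holomorphic for $t<1-\frac1k$. So a subsequence converges to a $J$-holomorphic $v$ on $\R\times(0,1)$, which extends to $t=0$ with boundary on $L$.

Put $\tilde u_k=\phi^1_K\circ(\phi_K^{\chi(t)})^{-1}\circ u_k$. This map equals $u_k$ at $t=1$ and equals $\phi_K^1\circ u_k$ for $t\le1-\frac1k$. By \eqref{eq}, $|\p_t\tilde u_k|\le C|\p_su_k|$. Hence $\int\dist(\phi^1_K(v(s,t)),L)^2ds\le C(1-t)$ on bounded intervals. By part 2 of Lemma \ref{limit}, applied to $L'$, the map $v$ extends to $t=1$ with boundary on $L'$.

So $v$ is a $J$-strip of area at most $e'$. By (b) it avoids $B$ on $[-4,4]\times[0,\sigma]$ for some $\sigma\in(0,\frac12)$. Choose $s_-\in(-4,-3)$, $s_0\in(-1,0)$ and $s_+\in(3,4)$ such that a subsequence converges uniformly on the three corresponding vertical segments. For large $k$, this gives 1.\ and the claim about the sides of $Q$. The points of $Q\cap u_k^{-1}(Z)$ have height tending to $0$, so they are shielded by Lemma \ref{shield}. This is a contradiction.
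\end{proof}

\subsection{The maximum principle}
Fix $\kappa,\eps,R_0$ and a single $\rho<1$ for which the last three lemmas hold. Take $\rho$ so small that $F\cap N_\rho\subset\operatorname{int}B$ and $N_\rho\cap Z=\emptyset$. By (f3) we can then fix $\delta<\rho/4$ such that
$$m:=\max_{B\cap N_{2\delta}}f\ <\ \min_{F\cap\{\rho/2\le r\le\rho\}}f .$$
A family $J_z$ is \emph{admissible} if it is $\rho$-close to $J$ as above and equals $J$ outside $N_\delta$.

\begin{lemma}\label{max}
Let $u$ be a map on a closed disk $\Sigma$ with $u(\p\Sigma)\subset N_\delta\cup(F\cap N_\rho)$. Let $Q$ be either $\Sigma$, in which case we assume that $u$ meets $N_\delta$, or a subdisk cut off by an arc on which $u$ lies in $N_{2\delta}\cup(M\setminus B)$. Suppose that $u$ is $J$-holomorphic, and smooth up to the boundary, on $Q\setminus u^{-1}(N_\delta)$. Suppose also that all points of $Q\cap u^{-1}(Z)$ are shielded. Then $u(Q\cap\p\Sigma)\subset N_{\rho/2}$.
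\end{lemma}
\begin{proof}
Otherwise there are $z_0\in Q\cap\p\Sigma$ and $m'$ with $u(z_0)\in F$ and $f(u(z_0))>m'>m\ge0$. Let $W$ be the component containing $z_0$ of
$$\{z\in Q:\ u(z)\in\operatorname{int}B,\ f(u(z))>m'\}.$$
Its closure is connected, meets $\p\Sigma$ and lies in $u^{-1}(B)$, so it contains no shielded point. It therefore avoids $u^{-1}(Z)$, and hence $u^{-1}(\p B)$. It also avoids $u^{-1}(N_{2\delta})$ and the cutting arc.

Thus $f\circ u=m'$ on the frontier of $W$ in $Q$, and the maximum of $f\circ u$ on $\overline W$ is attained in $W$. By (f1), (f2), the strong maximum principle and Hopf's boundary lemma, $f\circ u$ is constant on $W$. So the frontier is empty and $W=Q$. This is absurd, since $Q$ contains a point mapped into $N_{2\delta}$ or outside $B$.
\end{proof}

\section{The Floer complex of a fibre and its homology.}\label{floer}

By the monotonicity lemma there is $\hbar>0$ with the following property. A connected curve with boundary in $N_\delta\cup F$, which is $J$-holomorphic outside $N_\delta$ and meets both $N_\delta$ and $\{r=\rho\}$, has area at least $\hbar$. Choose an interval $I=[a_0,\eta)$ with
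$$0<2\eta<\hbar,\qquad a_0<\min(-\|K\|,-\eta),\qquad\eta-a_0<e' .$$
We leave room to move $a_0$ and $\eta$ slightly.

\subsection{Hamiltonians and generators}
We use Hamiltonians $H=h(r)$, extended to $M$ by a constant, of the following shape. The function $h$ is a positive multiple of $r^2$ near $0$. It satisfies $h''>0$ on $[0,r_1)$ and $h''<0$ on $(r_1,\delta/2)$, and it is constant for $r\ge\delta/2$. The maximal slope $h'(r_1)$ is not the length of a geodesic loop at $p$.

The Lagrangian $F_H=\phi^1_H(F)$ agrees with $F$ outside $N_\delta$. In $\{r<\delta/2\}$ it meets $F$ transversely, in finitely many points. Each such point $x$ corresponds to a geodesic loop $\gamma_x$ of length $h'(r)$, which is constant when $x=p$. Its \emph{local action} is
$$\Aa_0(x)=h(r)-rh'(r).$$
The function $h-rh'$ decreases on $[0,r_1]$ and increases on $[r_1,\delta/2]$.

Choose an increasing sequence $H_j=h_j(r)$ such that $h_j(r)\to\infty$ for every $r>0$ and $\min(h_j-rh_j')\to0$. For this, let the maximal slope tend to infinity and $r_1h'_j(r_1)$ to zero. The group $\om(\pi_2(M))$ is discrete, with gaps larger than $e'$. So we can arrange that the constants $C_j=h_j(\delta)$ avoid a neighborhood of $\bar I+\om(\pi_2(M))$. We also arrange that $F_{H_j}$ and $F_{H_{j+1}}$ have no transverse intersection point with $F$ in common, other than $p$.

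A \emph{generator} is a pair $(x,\beta)$, where $x$ is a transverse point of $F_H\cap F$ and $\beta\in H_2(M,L)$ is the class of a disk with boundary $\gamma_x$. Its action and degree are
$$\Aa(x,\beta)=\Aa_0(x)-\om(\beta),\qquad|x,\beta|=\operatorname{ind}(x)+\mu(\beta).$$
Here $\operatorname{ind}(x)$ is the usual homological degree of $x$ in $T^*L$, with $\operatorname{ind}(p)=0$. The non-transverse intersection points have local action $C_j$ and constant loops, so their actions never lie in $\bar I$.

Call $a$ \emph{regular} if no number $a+\om(\beta)$ is a local action of some $H_j$. This excludes countably many values, and implies $a+\om(\beta)\neq0$. We take $a_0$ and $\pm\eta$ regular.

\subsection{The complex}
Let $\widetilde{CF}{}^I(H_j)$ be the $\Bbbk$-vector space spanned by the generators with action in $I$. Its differential counts rigid strips that are holomorphic for an admissible $J_t$ and satisfy
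$$u(s,0)\in F_{H_j}\cap N_\rho,\qquad u(s,1)\in F\cap N_\rho,\qquad u(\pm\infty)=x_\pm .$$
Such a strip is a disk with boundary in $U$, so it has a class $[u]\in H_2(M,L)$. It contributes $(x_-,\beta_-)$ to the differential of $(x_+,\beta_+)$, where $\beta_-=\beta_+-[u]$. Stokes' theorem and the index formula give
$$\int u^*\om=\Aa(x_-,\beta_-)-\Aa(x_+,\beta_+),\qquad\operatorname{index}(u)=|x_+,\beta_+|-|x_-,\beta_-| .$$
So the differential raises the action and lowers the degree by one.

We define continuation maps $\widetilde{CF}{}^I(H_j)\to\widetilde{CF}{}^I(H_{j+1})$ in the same way, with the moving boundary condition $u(s,0)\in F_{H_s}\cap N_\rho$. Here $H_s$ decreases from $H_{j+1}$ to $H_j$ through convex combinations. The area acquires the extra term $\int\p_sH_s(u(s,0))\,ds\le0$, so these maps do not lower the action. If $\operatorname{char}\Bbbk\ne2$, all signs are twisted by the class in $H^2(M;\Z/2)$ that extends $w_2(L)$.

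\begin{proposition}\label{complex}
For generic admissible data these counts define chain complexes and chain maps. The generators with $\beta\notin\Gamma$ span subcomplexes, which the chain maps preserve.
\end{proposition}
\begin{proof}
The Fredholm, gluing and orientation theory is the standard one \cite{Se}. Admissible structures can be varied inside $N_\delta$, where all asymptotic limits lie, so non-constant solutions are generically regular. The only constant continuation strip is the one at $p$. It has index $0$, and it is regular because the linearized area identity shows that it has no kernel.

It remains to prove compactness. All the strips have area less than $e'$. By Lemmas \ref{shield} and \ref{max}, their boundaries lie in $N_{\rho/2}$. So they never approach the edge of the Lagrangians. There are no sphere bubbles, since $e'<A_M$. Each $F_{H_s}\cap N_\rho$ is contractible, so the area of a disk bubble would also be a value of $\om$ on $\pi_2(M)$, and there are none of these either. Breaking occurs at intersection points whose action lies between those of the two ends, hence at generators. The usual identities follow.

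By Lemma \ref{class}, $[u]\in\Gamma$ for every strip. So $\beta_-\in\Gamma$ implies $\beta_+=\beta_-+[u]\in\Gamma$.
\end{proof}

Let $CF^I(H_j)$ be the quotient by this subcomplex. For regular $a<b$ in $\bar I$, let $CF^{[a,b)}(H_j)$ be its subquotient spanned by the generators with action in $[a,b)$. Put
$$V_*^{[a,b)}=\varinjlim_jH_*\big(CF^{[a,b)}(H_j)\big).$$
For $a<b<c$ there is an exact sequence
\begin{equation}\label{les}
\dots\to V_d^{[b,c)}\to V_d^{[a,c)}\to V_d^{[a,b)}\to V_{d-1}^{[b,c)}\to\cdots .
\end{equation}

\subsection{The computation in the cotangent bundle}
In this subsection we work in $T^*L$, with the whole fibre $F$ and the local action. The substitution $u\mapsto\phi_H^{t-1}\circ u$ turns our strips into ordinary Floer trajectories with boundary on $F$. Moving boundary conditions induce the usual continuation maps on filtered homology. Indeed, radial Hamiltonians commute, so the two kinds of data are joined by a convex family satisfying the same energy inequality.

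We use the following result of \cite{AbS}, with signs as in \cite{Ab}. For radial $G$ that is linear at infinity, the Floer homology $HF(G)$ of $F$ depends only on the slope. The direct limit $HW$ over the slopes is isomorphic to $H_*(\Omega L;\Bbbk)$, compatibly with the degree and with the splitting by $\pi_1(L)$. Moreover $HW$ is a ring with unit, and the unit is the class counting disks with one output. As $HW\ne0$, the unit is not zero.

\begin{lemma}\label{local}
Let $a<b$ be local actions of no $H_j$. Then $\varinjlim HF^{[a,b)}(H_j)$ is isomorphic to $HW$ by continuation if $a<0<b$, and is zero otherwise.
\end{lemma}
\begin{proof}
The local actions of $H_j$ have a lower bound that tends to $0$. In view of the exact sequence of action windows, it is enough to construct isomorphisms $\varinjlim HF^{<b}(H_j)\to HW$, for $b>0$, that commute with the projections $HF^{<b}\to HF^{<a}$ for $0<a<b$.

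Let $G\ge H_j$ be convex, zero on $L$ and linear at infinity. Its chords have non-positive action, so continuation gives
$$HF^{<b}(H_j)\to HF^{<b}(G)=HF(G)\to HW .$$
These maps are independent of $G$ and compatible with changes of $j$ and $b$. We show that their limit is bijective.

Let $j$ be so large that $C_j>b$. Let $\bar r_j$ be the point of the concave part at which $h_j-rh_j'=b$, and put $\ell_j=h_j'(\bar r_j)$. Let $G_j$ equal $h_j$ for $r\le\bar r_j$ and equal the tangent line $b+\ell_jr$ beyond. Smooth it near $\bar r_j$, where there is no chord. Then $G_j\ge H_j$, and the chords of $G_j$ are exactly the chords of $H_j$ of action less than $b$.

The continuation map $HF^{<b}(H_j)\to HF(G_j)$ is an isomorphism, by the argument of \cite[Lemma 7.2]{AS}. To see this, take a level $r_*$ above all these chords and below the smoothing. Take almost complex structures of contact type near it, and a monotone homotopy that is stationary up to a slightly higher level. Suppose that a trajectory has a non-empty part $\Sigma'$ above $r_*$, which we may assume to be a regular value. Since $\int_{\p\Sigma'}dt=0$, Stokes' theorem gives
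$$0<E(u|_{\Sigma'})\le\int_{\p\Sigma'}\big(u^*\lambda-h_j(r_*)\,dt\big)=\int_{\p\Sigma'}\big(u^*\lambda-r_*h_j'(r_*)\,dt\big).$$
The last integrand vanishes on the boundary of the strip, and is non-positive on the level $r_*$ by the contact type condition. This is a contradiction. So the two differentials agree, and the continuation map is the identity on chains.

Finally, $b+\ell_jr\ge h_j(r)$ shows that $\ell_j\to\infty$. For fixed $j$ we have $G_{j'}\ge G_j$ for all large $j'$, since $h_{j'}\to\infty$ off $0$. So the limit of the groups $HF^{<b}(H_j)\cong HF(G_j)$ is $HW$.
\end{proof}

\begin{proposition}\label{short}
For regular $a<b$ in $\bar I$ with $b-a<\hbar$,
$$V_d^{[a,b)}\cong\bigoplus_{(c,\beta)}H_{d-\mu(\beta)}(\Omega_cL;\Bbbk).$$
Here $\Omega_cL$ is the component of $c\in\pi_1(L,p)$, and $\beta$ runs over the classes in $\Gamma$ of disks with boundary in $c$ that satisfy $a<-\om(\beta)<b$.
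\end{proposition}
\begin{proof}
Extend $J$ from $U$ to $T^*L$, of contact type at infinity. All strips that contribute in this window have area less than $\hbar$. They therefore stay in $N_\rho$, whether we count them in $M$ or in $T^*L$. In particular they preserve $c$ and $\beta$. So the direct system of complexes splits over the pairs $(c,\beta)$. Each summand is the part in the class $c$ of the system in $T^*L$, for the window $[a+\om(\beta),b+\om(\beta))$ and with degrees shifted by $\mu(\beta)$. Apply Lemma \ref{local}.
\end{proof}

\section{Proof of the main theorem and comments.}

\subsection{The unit is a boundary}\label{kill}
Let $\Sigma$ be the closed disk obtained by adding the points $\pm\infty$ to $\R\times[0,1]$. We place an output puncture at the boundary point $z_*=(0,0)$, and measure length on $\p\Sigma$ by a fixed conformal identification with $D$. For $\tau\in[0,2]$ we choose two families of functions, depending smoothly on $\tau$.

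The first is $\zeta_\tau:\R\to[0,1]$, supported in $[-R_0-1,R_0+1]$, non-decreasing for $s\le0$ and non-increasing for $s\ge0$. We require that $\zeta_0=0$, that $\zeta_\tau(0)>0$ for $\tau>0$, and that $\zeta_\tau=1$ on $[-R_0,R_0]$ for $\tau\ge1$.

The second is $\theta_\tau:\p\Sigma\setminus\{z_*\}\to[0,1]$. It is non-increasing counterclockwise, equal to $1$ just after $z_*$ and to $0$ just before $z_*$. For a small $\nu>0$ to be chosen below, and some $c_0>0$, we require:
\begin{itemize}
\item[-] $|d\theta_\tau|\ge c_0$ outside $[-\nu,\nu]\times\{0\}$ when $\tau\le1$;
\item[-] $|d\theta_\tau|\ge c_0$ outside $[-2,2]\times\{0\}$ for all $\tau$;
\item[-] $\theta_2=0$ on $[-1,0)\times\{0\}$.
\end{itemize}

Put $H=H_j$. For a generator $(x,\beta)$ with action in $I$, let $\mathcal M(x,\beta)$ be the space of pairs $(\tau,u)$ such that $u$ solves \eqref{eq} with $\zeta=\zeta_\tau$ and an admissible family $J_z$, and
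$$u(z)\in\phi_H^{\theta_\tau(z)}(F)\cap N_\rho\ \text{ on }\p\Sigma,\qquad u(z_*)=x,\qquad[u]=-\beta .$$
Near $z_*$ the family $J_z$ agrees, in strip-like coordinates, with the one used for the differential.

On $\phi^\theta_H(F)$ the form $\lambda$ has the primitive $\theta(rh'-h)$. Along $\p\Sigma$, the form $u^*\lambda$ is the differential of this primitive plus $H(u)\,d\theta_\tau$. Stokes' theorem and equation \eqref{eq} therefore give
$$\int u^*\om=\Aa(x,\beta)-\int_{\p\Sigma}H(u)\,|d\theta_\tau|,\qquad E(u)=\int u^*\om+\int\zeta_\tau'(s)K^\eps_t(u)\,ds\,dt .$$
The last integral is at most $\|K\|$. Hence
\begin{equation}\label{energy}
E(u)+\int_{\p\Sigma}H(u)\,|d\theta_\tau|\le\Aa(x,\beta)+\|K\|<e' .
\end{equation}

Let $1_j$ be the count of the rigid solutions with $\tau=0$. These have area at most $\Aa(x,\beta)$, so $0\le\Aa(x,\beta)<\eta<\hbar$. They thus stay in $N_\rho$, have $\beta=0$, and are precisely the disks that define the unit in $T^*L$. By Lemma \ref{local} and Proposition \ref{short}, for large $j$ the chain $1_j$ is a cycle of $CF_0^{[-\eta,\eta)}(H_j)$ whose class in $V_0^{[-\eta,\eta)}$ is not zero.

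\begin{proposition}\label{bdry}
For large $j$, the cycle $1_j$ is a boundary in $CF^I(H_j)$.
\end{proposition}
\begin{proof}
We first show that, for $\nu$ small and $j$ large, every element of $\mathcal M(x,\beta)$ has its boundary in $N_{\rho/2}$. Let $z_0\in\p\Sigma$. If $\tau\ge1$ and $z_0\in[-3,3]\times\{0\}$, then $u(z_0)\in N_{\rho/2}$ by Lemmas \ref{long} and \ref{max}.

For the other cases, fix a compact family of conformal embeddings $(D^+,[-1,1])\to(\Sigma,\p\Sigma)$, one centered at each boundary point. We take their images disjoint from the support of the Hamiltonian term in \eqref{eq}. We also take them disjoint from $[-2,2]\times\{0\}$ when the center is not in $[-3,3]\times\{0\}$. This family does not depend on $\nu$ or $j$.

On the diameter of the half-disk at $z_0$, we have $|d\theta_\tau|\ge c_0$ except on a set of length $O(\nu)$. Since $H=C_j$ outside $N_\delta$, inequality \eqref{energy} shows that
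$$T=\{t\in(0,\kappa):u(t)\notin N_\delta\}$$
has measure at most $\nu'=C\big(\nu+e'/(c_0C_j)\big)$. Let $\ell(t)$ be the length of the image of the semicircle of radius $t$. Then
$$\int_0^\kappa\ell(t)^2\,\frac{dt}t\le Ce',\qquad\int_{(0,\kappa)\setminus T}\frac{dt}t\ge\log\frac\kappa{\nu'} .$$
So some $t\notin T$ has $\ell(t)^2\le Ce'/\log(\kappa/\nu')$. Choose $\nu$ small and then $j$ large. The image of this semicircle then starts in $N_\delta$ and is so short that it lies in $N_{2\delta}$. Lemmas \ref{shield} and \ref{max}, applied to the half-disk of radius $t$, give $u(z_0)\in N_{\rho/2}$.

As in Proposition \ref{complex}, there is no bubbling and generic admissible data are regular. The constant map at $p$ is a regular solution for $\tau=0$. It is not a solution for $\tau>0$, because $p\notin L'$ is not fixed by $\phi^1_K$. By \eqref{energy}, every output has action at least $-\|K\|>a_0$. So a family in $\mathcal M(x,\beta)$ can break only at a generator with action in $I$.

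There is no solution with $\tau=2$. Such a solution would map $[-1,0]\times\{0\}$ into $F\cap N_\rho\subset B$, contrary to part 1 of Lemma \ref{long}.

Let $y$ be the count of the zero-dimensional spaces $\mathcal M(x,\beta)$. The ends of the one-dimensional spaces are the solutions with $\tau=0$, and the elements of zero-dimensional spaces followed by a rigid strip. Hence $dy=\pm1_j$ in $\widetilde{CF}{}^I(H_j)$, and so also in its quotient.
\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of Theorem \ref{main}]
For large $j$, the class of $1_j$ is non-zero in $V_0^{[-\eta,\eta)}$, and it vanishes in $V_0^{[a_0,\eta)}$ by Proposition \ref{bdry}. The exact sequence \eqref{les} gives $V_1^{[a_0,-\eta)}\ne0$. Cut $[a_0,-\eta)$ at regular values into intervals shorter than $\hbar$. By \eqref{les} again, $V_1\ne0$ for one of them. By Proposition \ref{short} there is $\beta\in\Gamma$ with
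$$\eta<\om(\beta)<-a_0<e',\qquad H_{1-\mu(\beta)}(\Omega L;\Bbbk)\ne0 .$$
This class is a non-empty sum of classes of $J$-disks, and $\om(\beta)\le e$ by (a). This is alternative ii.
\end{proof}

\noindent{\bf Concluding remark.} Theorem \ref{main} falls short of a complete answer in two respects. First, the bound $\nabla(L,L')<A_M$ excludes spheres and disks on the wrapped fibre, and we have not removed it. Second, we do not determine exactly which manifolds are uniruled in all their displaceable embeddings. Among prime orientable $3$-manifolds the answer is now known in this range: all but $S^1\times S^2$ are even, and $S^1\times S^2$ has a non-uniruled embedding. For $T^3\#T^3$ the theorem gives only the dichotomy. In the same way, it does not contain the statement of \cite{CL} when $E(L)\ge A_M$, or for those non-nilpotent manifolds of Remark \ref{compare} that fail to be even.

\end{document}
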